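\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,latexsym}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\step}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent}
\def\LL{,\ldots,}

\title{A polynomial bound on the chromatic number\\ of graphs with no long induced path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gy\'arf\'as showed in the 1980s that a graph with no induced $t$-vertex path has chromatic number at most exponential in its clique
number. A polynomial bound was known only for $t\le 5$. We prove a polynomial bound for every $t$, and more generally whenever the
excluded induced subgraph is a broom (a path with extra leaves at one end). Thus all paths and all brooms satisfy the polynomial
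form of the Gy\'arf\'as-Sumner conjecture. The proof combines a new decomposition theorem with the recently established
Erd\H{o}s-Hajnal property of paths.
\end{abstract}

\section{Introduction}

We write $\chi(G)$ and $\omega(G)$ for the chromatic number and clique number of a graph $G$. We say that $G$ {\em contains} $H$
if $H$ is isomorphic to an induced subgraph of $G$, and otherwise $G$ is {\em $H$-free}. A class of graphs on which $\chi$ is bounded by a
function of $\omega$ is called {\em $\chi$-bounded}, and it is {\em polynomially $\chi$-bounded} if for some $c$, all its members $G$
satisfy $\chi(G)\le\omega(G)^c$. Gy\'arf\'as~\cite{gyarfas} and Sumner~\cite{sumner} independently proposed:

\begin{thm}\label{GS}
{\bf Conjecture: }If $H$ is a forest, then the $H$-free graphs form a $\chi$-bounded class.
\end{thm}

A hereditary class can be $\chi$-bounded without being polynomially $\chi$-bounded~\cite{BDW}, so even when \ref{GS} is known for a forest
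$H$, one can ask for more. Following~\cite{poly6}, we call $H$ {\em good} when the $H$-free graphs are polynomially $\chi$-bounded.

The basic test case is the $t$-vertex path $P_t$. Gy\'arf\'as~\cite{gyarfasworld} proved that $P_t$-free graphs satisfy
$\chi\le (t-1)^{\omega-1}$, and Esperet, Lemoine, Maffray and Morel~\cite{ELMM} asked whether every path is good. The base of the
exponential has since been lowered~\cite{GHM,oum}, but subexponential bounds have appeared only for short paths. Scott, Seymour and Spirkl
showed that every $P_5$-free tree is good~\cite{poly3}, and gave a quasi-polynomial bound for $P_5$ itself~\cite{poly4}.
Nguyen~\cite{nguyenP5} then proved that $P_5$ is good, and Huang, Zhou and Zhou~\cite{HZZP6} gave a quasi-polynomial bound for $P_6$.
Here we answer the question for all $t$:

\begin{thm}\label{paths}
For every integer $t\ge1$ there exists $c$ such that $\chi(G)\le \omega(G)^c$ for every $P_t$-free graph $G$.
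\end{thm}

The result extends beyond paths. For $t,p\ge 1$, a {\em $(t,p)$-broom} consists of a path $v_1\hbox{-}\cdots\hbox{-}v_t$ together with $p$
further vertices, each adjacent only to $v_t$. We call $v_1$ its {\em root}, and the $p$ further vertices its {\em bristles}. The
$(3,p)$-brooms were shown to be good in~\cite{liu,poly3}. We will prove:

\begin{thm}\label{brooms}
Every broom is good.
\end{thm}

The closest earlier theorem about long paths and brooms is due to Chudnovsky, Scott, Seymour and Spirkl~\cite{poly6}, who obtained
a polynomial bound when a second forest is excluded as well:

\begin{thm}\label{CSSS}
Suppose that $H_1$ is a forest with all components good, and that $H_2$ is a broom or is obtained from a good forest by adding
components that are paths. Then the graphs containing neither $H_1$ nor $H_2$ form a polynomially $\chi$-bounded class.
\end{thm}

They deduced that adding a component $P_4$ to a good forest keeps it good. Our results show that $H_1$ is never needed in \ref{CSSS}.
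When $H_2$ is a broom, this is \ref{brooms}. In the other case \ref{paths} allows us to take $H_1=H_2$, and we obtain:

\begin{thm}\label{union}
A forest obtained from a good forest by adding components that are paths, of any lengths, is good.
\end{thm}

The proofs of \ref{paths} and \ref{brooms} use one substantial outside result, the Erd\H{o}s-Hajnal property of paths. It was proved
independently in recent preprints of Huang, Zhou and Zhou~\cite{HZZEH} and of Nguyen~\cite{nguyenEH}.

\begin{thm}\label{EH}
For every $t\ge1$ there is an integer $\beta\ge1$ such that every $P_t$-free graph $G$ has a clique or stable set of cardinality
at least $|V(G)|^{1/\beta}$.
\end{thm}

The plan of deriving a polynomial bound on $\chi$ from the Erd\H{o}s-Hajnal property comes from~\cite{nguyenP5}, although our derivation
is different. The exponents we obtain are very large, and we have not tried to reduce them.

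We need some terminology. Graphs are finite and simple. For $X\subseteq V(G)$, we write $\chi(X)$, $\omega(X)$ and $\alpha(X)$ for the
chromatic, clique and stability numbers of the induced subgraph $G[X]$, and we call $X$ {\em connected} if it is nonempty and $G[X]$ is
connected. Every nonempty set has a connected subset with the same chromatic number. Two sets {\em touch} if they intersect or are joined
by an edge, and otherwise they are {\em anticomplete}. Two disjoint sets are {\em complete} if all edges between them are present.

The set of neighbours of $v$ is $N(v)$. A vertex $v$ {\em attaches} to $X$ if $v\notin X$ and $v$ has a neighbour in $X$; and $v$ is
{\em mixed} on $X$ if it attaches to $X$ and is not complete to $X$. Thus, if a connected set touches $X$ and is not a subset of $X$, then
one of its vertices attaches to $X$. We say $v$ is {\em $\sigma$-dense} to $X$ if $\chi(X\setminus N(v))\le\sigma$.

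A {\em model} of a graph $Q$ in $G$ is a family $(A_x:x\in V(Q))$ of pairwise disjoint connected sets, such that distinct $A_x,A_y$ touch
if and only if $x,y$ are adjacent. A $P_t$-free graph has no model of $P_t$, since within the union of such a model, a shortest path
between the first and last sets has at least $t$ vertices. So every graph with a model in a $P_t$-free graph is itself $P_t$-free.

\section{Reducing the problem}

Our main tool is a decomposition theorem for graphs in which cliques cannot be built freely. Imagine choosing the vertices of a clique
one at a time, against an opponent who may rule out a set of chromatic number at most $s$ before each choice. We are interested in graphs
where the opponent can stop us from choosing more than $k$ vertices.

Precisely, let $k\ge0$ be an integer and let $s\ge1$ be real. We say $G$ is {\em $(k,s)$-shallow} if there is a set $\mathcal S$ of
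sequences of vertices, each of length at most $k$, such that the empty sequence is in $\mathcal S$, and for every
$(v_1\LL v_j)\in\mathcal S$, the set
$$\{v\in V(G):\ v\text{ is adjacent to all of }v_1\LL v_j,\text{ and }(v_1\LL v_j,v)\notin\mathcal S\}$$
has chromatic number at most $s$. We call this the {\em forbidden set} of the sequence. Being $(k,s)$-shallow is preserved by taking
induced subgraphs, and by increasing $k$ or $s$. Every graph $G$ is $(\omega(G),1)$-shallow.

Two disjoint sets $B,B'$ are {\em $\lambda$-linked} if $A$ touches $A'$ for all $A\subseteq B$ and $A'\subseteq B'$ with
$\chi(A)\ge\chi(B)/\lambda$ and $\chi(A')\ge\chi(B')/\lambda$. A {\em $(k,\lambda,s)$-mosaic} in $G$ consists of a non-null graph $R$
(its {\em pattern}), pairwise disjoint sets $M_i\subseteq V(G)$ for $i\in V(R)$, and subsets $B_i\subseteq M_i$, such that:
\begin{itemize}
\item $\omega(R)\le k$, and $\chi(B_i)\ge\lambda s$ for each $i$;
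\item if $i,j$ are distinct and nonadjacent in $R$, then $M_i,M_j$ are anticomplete; and
\item if $i,j$ are adjacent in $R$, then $B_i,B_j$ are $\lambda$-linked.
\end{itemize}
Its {\em ratio} is $\chi(\bigcup_i M_i)/\max_i\chi(M_i)$. By the second bullet, the ratio is at most $\chi(R)$. In the next section we
will show:

\begin{thm}\label{mosaic}
Let $t,k\ge2$ and $p\ge1$ be integers, and let $\lambda\ge k$ and $s\ge1$. Let $G$ be a $(k,s)$-shallow graph that contains no
$(t,p)$-broom, where $s\ge\omega(G)^{2p}$ if $p>1$. If $\chi(G)\ge\lambda^{6t^2}s$, then $G$ has a $(k,\lambda,s)$-mosaic with ratio at
least $\lambda$.
\end{thm}

This takes us from paths to brooms. We need the standard Ramsey bound that if $\omega(G)\ge2$, then every set of at least $\omega(G)^y$
vertices includes a stable set of cardinality $y$. We also need the next lemma, whose proof is an argument of
Gy\'arf\'as~\cite{gyarfasworld} as presented in~\cite{poly6}.

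\begin{thm}\label{rooted}
Let $p\ge1$, let $G$ be connected, and let $A,Z\subseteq V(G)$ be disjoint and nonempty, where $\chi(Z)>\omega(G)^{2p}$ if $p>1$.
Then for some $r\ge1$ there is an induced $(r,p)$-broom in $G$ that meets $A$ precisely in its root and has all its bristles in $Z$.
\end{thm}
\Proof
For $p=1$, a shortest path from $A$ to $Z$ will do, so let $p>1$. Some $v\in Z$ has at least $\omega(G)^{2p}$ neighbours in $Z$, and among
them is a stable set $L$ with $|L|=2p$. Take a shortest path from $A$ to a vertex with a neighbour in $L\cup\{v\}$, and let $u$ be its last
vertex. This path is disjoint from $L\cup\{v\}$, and only $u$ has a neighbour there. If $u$ has $p$ neighbours in $L$, use them as
bristles. If not, extend the path to $v$, directly if $u,v$ are adjacent and otherwise through a neighbour of $u$ in $L$, and use $p$
non-neighbours of $u$ in $L$ as bristles. This proves \ref{rooted}.~\bbox

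\noindent{\bf Proof of \ref{brooms}, assuming \ref{paths} and \ref{mosaic}.\ }
Let $G$ contain no $(t,p)$-broom; we may assume that $t\ge2$ and $k=\omega(G)\ge2$. Let $c\ge1$ satisfy \ref{paths} for $P_{t+1}$, and put
$\lambda=k^{c+1}$ and $s=k^{2p}$. Suppose that $\chi(G)\ge\lambda^{6t^2}s$. Since $G$ is $(k,s)$-shallow, \ref{mosaic} gives a mosaic whose
pattern $R$ satisfies $\chi(R)\ge\lambda>\omega(R)^c$. So $R$ has an induced path with $t+1$ vertices, say $1\LL t+1$ in order.

Choose a connected set $A_i\subseteq B_i$ with $\chi(A_i)=\chi(B_i)$ for $1\le i\le t+1$. These sets form a model of $P_{t+1}$. Apply
\ref{rooted} to the subgraph induced on their union, with $A=A_1$ and $Z=A_{t+1}$. Every path of this subgraph from $A_1$ to $A_{t+1}$ has
at least $t+1$ vertices, so the broom we obtain has $r\ge t$, a contradiction. This proves \ref{brooms}.~\bbox

We will prove \ref{paths} by induction on $t$, and for fixed $t$ by a second induction, over graphs that remain $P_t$-free when tails
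of increasing length are added to their vertices. Fix $t$, and let $n\ge0$. An {\em $n$-frame} for $G$ is a $P_t$-free graph $F$, with $G$ as
an induced subgraph, together with pairwise disjoint sets $T_v=\{v,v^1\LL v^n\}\subseteq V(F)$ for $v\in V(G)$ (the {\em tails}), such that:
\begin{itemize}
\item $v\hbox{-}v^1\hbox{-}\cdots\hbox{-}v^n$ is an induced path of $F$, for each $v\in V(G)$;
\item if $u,v\in V(G)$ are distinct and nonadjacent, then $T_u,T_v$ are anticomplete;
\item if $u,v\in V(G)$ are distinct and $u$ has a neighbour in $T_v\setminus\{v\}$, then $u$ is adjacent to $v^1$; and
\item if $n\ge1$, some vertex of $F$ in none of the tails (the {\em apex}) is adjacent to $v$ and nonadjacent to $v^1$, for every $v\in V(G)$.
\end{itemize}
Let $\mathcal C_n$ be the class of graphs that have an $n$-frame. It is closed under taking induced subgraphs, and its members are
$P_t$-free. The inductive step is:

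\begin{thm}\label{descent}
Let $t\ge4$ and $n\ge0$. If $P_{t-1}$ is good and $\mathcal C_{n+1}$ is polynomially $\chi$-bounded, then $\mathcal C_n$ is polynomially
$\chi$-bounded.
\end{thm}

\noindent{\bf Proof of \ref{paths}, assuming \ref{descent}.\ }
The components of a $P_3$-free graph are complete, so we may assume that $t\ge4$ and that $P_{t-1}$ is good. A tail of a $(t-1)$-frame would
induce $P_t$, so only the null graph belongs to $\mathcal C_{t-1}$. By \ref{descent}, applied for $n=t-2\LL0$ in turn, $\mathcal C_0$ is
polynomially $\chi$-bounded. But every $P_t$-free graph is a $0$-frame for itself. This proves \ref{paths}.~\bbox

It remains to prove \ref{mosaic} and \ref{descent}. For \ref{descent}, we will show that a minimal counterexample is $(k,s)$-shallow for
smaller and smaller $k$, with $s$ staying well below its chromatic number, until this becomes impossible. This is in the spirit of the
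iterative sparsification method of Nguyen, Scott and Seymour (see~\cite{density7}). Each round needs two objects inside every set of large
chromatic number. One is a vertex each of whose outside neighbours is complete to one of a few large sets; it is found in section 4. The
other is a large subset on which few of some prescribed vertices are mixed. It is found in section 5, and that is where frames are used.

\section{Constructing a mosaic}

In this section $t,p,k,\lambda,s,G$ are as in \ref{mosaic}, except that we assume nothing about $\chi(G)$ until the final proof. These
hypotheses pass to induced subgraphs. Let $\mathcal S$ show that $G$ is $(k,s)$-shallow, let $\Lambda=\lambda^{3t+3}$, and let ``mosaic''
mean $(k,\lambda,s)$-mosaic.

\begin{thm}\label{dense}
Let $\sigma\ge s$, and let $D_1\LL D_{k+1}\subseteq V(G)$, not necessarily disjoint, be such that every vertex of $D_i$ is $\sigma$-dense
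to $D_j$ whenever $i<j$. Then $\chi(D_j)\le(k+1)\sigma$ for some $j$.
\end{thm}
\Proof
If not, then for $j=1\LL k+1$ in turn we can choose $v_j\in D_j$ adjacent to $v_1\LL v_{j-1}$ and outside the forbidden set of
$(v_1\LL v_{j-1})$, since the vertices of $D_j$ to be avoided have chromatic number at most $k\sigma+s$. This gives a member of
$\mathcal S$ of length $k+1$, which is impossible. This proves \ref{dense}.~\bbox

A {\em $\sigma$-bag} is a pair $(D,C)$ with $D\subseteq C\subseteq V(G)$, such that $C$ is connected, $\chi(D)\ge\Lambda\sigma$, and every
vertex that attaches to $C$ is $\sigma$-dense to $D$. A bag is an approximate module. The next result is inspired by the theorem that
substitution preserves polynomial $\chi$-boundedness~\cite{CPST}, and by the right module partitions used in~\cite{BT}.

We will remove bags from $G$ one after another. The main difficulty is that a bag may lie inside a later one and be adjacent to only a part
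of it; we use labels to keep such pairs apart. Also, two bags may overlap heavily with neither including the other, and then we merge them.

\begin{thm}\label{bags}
Let $\sigma\ge s$ and $\mu>0$. Suppose that for every $Y\subseteq V(G)$ with $\chi(Y)\ge\mu$, there is a $\sigma$-bag $(D,C)$ with
$D\subseteq Y$ and $\chi(C\cap Y)\le\mu$. If $\chi(G)\ge\Lambda\mu$, then $G$ has a mosaic with ratio at least $\lambda$.
\end{thm}
\Proof
We proceed in steps $j=1,2,\ldots$. Step $j$ produces a $\sigma$-bag $(D_j,C_j)$, sets $B_j\subseteq M_j\subseteq X_j$, and a {\em label},
which is a sequence of $t$ positive integers.

Let $Y_j=V(G)\setminus(M_1\cup\cdots\cup M_{j-1})$. If $\chi(Y_j)<\mu$ we stop. Otherwise choose a $\sigma$-bag $(D_j,C_j)$ with
$D_j\subseteq Y_j$ and $\chi(C_j\cap Y_j)\le\mu$, and subject to this with $C_j$ minimal. For $i<j$ we have $Y_j\subseteq Y_i$, and so by the
choice made at step $i$, the set $C_j$ is not a proper subset of $C_i$.

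For distinct $g,h\le j$, write $g\to h$ if $\chi(D_g\cap C_h)>\sigma$. This defines a digraph on $\{1\LL j\}$. Let $S_j$ be the vertex set
of its strong component containing $j$, and let $X_j=\bigcup_{h\in S_j}C_h$. Then $X_j$ is connected. Write $i\prec j$ if $i<j$ and
$X_i\subseteq X_j$. This relation is transitive; and $i\prec j$ for all $i\in S_j\setminus\{j\}$, since then $S_i\subseteq S_j$.

Say that two steps {\em agree up to $a$} if their labels have the same first $a$ terms. Let $i<j$ and $1\le a\le t$, and let $v$ attach to
$X_i$. Let $F_a(v,i)$ be the set of $w\in B_i$ with the following property: for every $h\prec i$ that agrees with $i$ up to $a-1$, if $w$
attaches to $X_h$ then so does $v$. We say $v$ {\em $a$-covers} $i$ if $v$ attaches to $X_i$ and $\chi(F_a(v,i))>(k+1)\sigma$. This does not
depend on $j$. A vertex is {\em barred from $(x_1\LL x_a)$ at step $j$} if it $a$-covers some $i\prec j$ whose label begins with $x_1\LL x_a$.

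Now we choose the label $(x_1\LL x_t)$ of step $j$. Let $D^0=D_j$. For $a=1\LL t$ in turn, give each $v\in D^{a-1}$ a value, the least
positive integer $x$ such that $v$ is not barred from $(x_1\LL x_{a-1},x)$ at step $j$. Partition $D^{a-1}$ by value, let $D^a$ be a part with
the largest chromatic number, and let $x_a$ be its value. Put $B_j=D^t$, and let $M_j$ be the set of vertices in $X_j\cap Y_j$ that are not
barred at step $j$ from $(x_1\LL x_a)$ for any $a\in\{1\LL t\}$. Then $\emptyset\ne B_j\subseteq M_j$. This completes step $j$. The sets $M_j$
are disjoint and nonempty, so the process stops.

\step{1}{Let $Q$ be a connected set that touches $X_j$ and is not a proper subset of $C_h$ for any $h\in S_j$. Then $Q$ touches $C_h$ for
all $h\in S_j$. In particular, every vertex that attaches to $X_j$ is $\sigma$-dense to $D_j$.}
Let $g,h\in S_j$ with $g\to h$, and suppose that $Q$ touches $C_g$. If $Q=C_g$ then $Q$ meets $C_h$. Otherwise some vertex of $Q$ attaches to
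$C_g$, so is $\sigma$-dense to $D_g$, and so has a neighbour in $D_g\cap C_h$. Either way $Q$ touches $C_h$, and the first assertion follows by
strong connectivity. For the second, take $Q$ to be the single vertex; then it attaches to $C_j$. This proves (1).

\step{2}{For every $j$, all terms of the label of $j$ are at most $k$, and $\chi(B_j)\ge\lambda^{t+3}\sigma$.}
We use induction on $j$. The terms of earlier labels are at most $k$, so all values given at step $j$ are at most $k+1$. Hence
$\chi(B_j)\ge\Lambda\sigma/(k+1)^t\ge\lambda^{t+3}\sigma$. Suppose that the $a$th term of the label of $j$ is $k+1$. We will choose steps
$j=i_1\succ i_2\succ\cdots\succ i_{k+1}$, all agreeing up to $a-1$, and vertices $v_q\in B_{i_q}$, such that the $a$th term of the label of
$i_q$ is $k+2-q$, and $(v_1\LL v_q)\in\mathcal S$, and $v_q\in F_a(v_{q-1},i_q)$ for $q\ge2$.

Choose $v_1\in B_j$ outside the forbidden set of the empty sequence. Suppose that $i_q,v_q$ have been chosen, where $q\le k$. Since
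$v_q\in B_{i_q}$ received the value $k+2-q\ge2$, it $a$-covers some $i_{q+1}\prec i_q$ that agrees with $i_q$ up to $a-1$ and has $a$th term
$k+1-q$. In particular $v_q$ attaches to $X_{i_{q+1}}$. From the definition of $F_a$, so do $v_{q-1}\LL v_1$, in turn. By (1), each of
$v_1\LL v_q$ is $\sigma$-dense to $D_{i_{q+1}}$. Since $\chi(F_a(v_q,i_{q+1}))>k\sigma+s$, some $v_{q+1}\in F_a(v_q,i_{q+1})$ is adjacent to
all of them and is outside the forbidden set of $(v_1\LL v_q)$. In the end we have a member of $\mathcal S$ of length $k+1$, a contradiction.
This proves (2).

\step{3}{If $i\prec j$, and $i,j$ have the same label, then $M_j$ is anticomplete to $X_i$.}
Suppose first that $v\in M_j\cap X_i$. Then $v\in(X_i\cap Y_i)\setminus M_i$, so at step $i$ it was barred from an initial segment of the common
label. Since $\prec$ is transitive, it is barred from the same segment at step $j$, contradicting $v\in M_j$.

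Now suppose that some $v_1\in M_j$ attaches to $X_i$, and put $i_0=j$ and $i_1=i$. Let $1\le q<t$, and assume that $v_q\in M_{i_{q-1}}$
attaches to $X_{i_q}$, where $i_q\prec i_{q-1}$ and these two steps agree up to $a=t+1-q$. Since $v_q\in M_{i_{q-1}}$, it does not $a$-cover
$i_q$, and so $\chi(F_a(v_q,i_q))\le(k+1)\sigma$. By (1) and (2), $v_q$ has a neighbour $v_{q+1}\in B_{i_q}\setminus F_a(v_q,i_q)$. So there
exists $i_{q+1}\prec i_q$, agreeing with $i_q$ up to $a-1$, such that $v_{q+1}$ attaches to $X_{i_{q+1}}$ and $v_q$ does not. Since
$v_q\notin X_{i_q}\supseteq X_{i_{q+1}}$, it follows that $v_q$ has no neighbour in $X_{i_{q+1}}$.

This defines $v_1\LL v_t$. The sets $X_{i_1}\LL X_{i_t}$ are nested, so $v_1\hbox{-}\cdots\hbox{-}v_t$ is an induced path, disjoint from
$X_{i_t}$, and only $v_t$ has a neighbour in $X_{i_t}$. By (1) and (2), the neighbours of $v_t$ in $B_{i_t}$ have chromatic number more than
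$s$, so they include a stable set of cardinality $p$. This gives a $(t,p)$-broom, a contradiction, and proves (3).

\bigskip
Let $R$ be the graph whose vertices are the steps, in which distinct $i,j$ are adjacent if they have the same label, $X_i$ touches $X_j$, and
neither $i\prec j$ nor $j\prec i$. Let $K=k^{t+1}+1$; then $K+2\le\lambda^{t+2}$. Call $j$ {\em tidy} if $X_j$ is the union of at most $K$ of
the sets $C_h$ with $h\in S_j$. For adjacent $i,j$, write $i\Rightarrow j$ if $i\to h$ for some $h\in S_j$.

\step{4}{Let $i,j$ be adjacent in $R$ (with either the larger), where $j$ is tidy and $i\not\Rightarrow j$. Then the set of vertices in $D_i$
that are not $\sigma$-dense to $D_j$ has chromatic number at most $(K+1)\sigma$.}
Suppose that $X_j\subseteq C_h$ for some $h\in S_i$. If $j<i$ then $j\prec i$. If $j>i$, then $C_j=C_h$, because $C_j$ is not a proper subset of
$C_h$; so $j\to h\to j$, and hence $i\in S_j$ and $i\prec j$. Both are impossible, so there is no such $h$. By (1), $X_j$ touches $C_i$, and so
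some $w\in X_j$ attaches to $C_i$ and is $\sigma$-dense to $D_i$.

Since $j$ is tidy, $i\notin S_j$ and $i\not\Rightarrow j$, we have $\chi(D_i\cap X_j)\le K\sigma$. Every neighbour of $w$ in $D_i\setminus X_j$
attaches to $X_j$, and so is $\sigma$-dense to $D_j$ by (1). This proves (4).

\step{5}{The relation $\Rightarrow$ has no directed cycle, and every clique of $R$ whose members are tidy has cardinality at most $k$.}
Suppose there is a directed cycle; let $j$ be its largest member, and let $i$ be the next member. The cycle yields a closed directed walk of
$\to$ within $\{1\LL j\}$ through $i$ and $j$. So $i\in S_j$ and $i\prec j$, contradicting that $i,j$ are adjacent.

Consequently a clique of $k+1$ tidy steps could be ordered so that $i\not\Rightarrow j$ whenever $i$ comes before $j$. Delete from each $D_i$
the vertices that fail to be $\sigma$-dense to $D_j$ for some $j$ that comes after $i$. By (4), what remains has chromatic number at least
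$\Lambda\sigma-k(K+1)\sigma>(k+1)\sigma$, contrary to \ref{dense}. This proves (5).

\step{6}{Every step $j$ is tidy.}
We use induction on $j$. Choose $I\subseteq S_j$ such that the sets $C_h\;(h\in I)$ are the maximal members of $\{C_h:h\in S_j\}$, each
listed once. They have union $X_j$, and by (1) they pairwise touch. Let $g,h\in I\setminus\{j\}$ have the same label, with $g<h$. Some vertex of
$C_g$ attaches to $C_h$, and so has a neighbour in $B_h\subseteq M_h$. By (3), $g\not\prec h$, and so $g,h$ are adjacent in $R$. Thus by (5),
each label occurs at most $k$ times in $I\setminus\{j\}$. By (2) there are at most $k^t$ labels, so $|I|\le K$. This proves (6).

\bigskip
Consider the steps with some given label. If two of them $i,j$ are nonadjacent in $R$, then $M_i,M_j$ are anticomplete, by (3) and the
definition of $R$. If they are adjacent, then by (5) we may assume that $i\not\Rightarrow j$. By (2), $\chi(B_i)/\lambda$ and
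$\chi(B_j)/\lambda$ are at least $(K+2)\sigma$, so $B_i,B_j$ are $\lambda$-linked by (4) and (6). With (2) and (5), this shows that each label
that occurs gives a mosaic.

For $h\in S_j$ we have $\chi(C_h\cap Y_j)\le\mu$, so $\chi(M_j)\le K\mu$ by (6). If all these mosaics had ratio less than $\lambda$, then
$\chi(G)<\mu+k^t\lambda K\mu\le\Lambda\mu$, a contradiction. This proves \ref{bags}.~\bbox

To apply \ref{bags} we need a supply of bags. They come from sets that cannot be entered by a long broom.

\bigskip
\noindent{\bf Proof of \ref{mosaic}.\ }
Suppose that $\chi(G)\ge\lambda^{6t^2}s$ and $G$ has no mosaic with ratio at least $\lambda$. For $X\subseteq S\subseteq V(G)$ and $r\ge1$, say
$X$ is {\em $r$-closed in $S$} if there is no induced $(r',p)$-broom with $r'\ge r$ that has its root in $S\setminus X$ and all its other
vertices in $X$. The following are immediate:
\begin{itemize}
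\item $S$ is $r$-closed in $S$, and a set that is $r$-closed in $S$ is also $(r+1)$-closed in $S$;
\item if $X$ is $r$-closed in $S$, then so is the vertex set of each component of $G[X]$; and
\item if $X$ is $r$-closed in $S$, and $S$ is $r$-closed in $W$, then $X$ is $r$-closed in $W$.
\end{itemize}
Let $\sigma_r=\Lambda^{2r-2}s$. An {\em $r$-core} is a pair $(D,S)$ with $D\subseteq S\subseteq V(G)$ and $\chi(D)\ge\Lambda\sigma_r$, such that
$\chi(D\cap X)\le\sigma_r$ for every proper subset $X$ of $S$ that is $r$-closed in $S$. By the second bullet, $S$ is then connected.

\step{1}{For all $r\ge1$ and $W\subseteq V(G)$ with $\chi(W)\ge\sigma_{r+1}$, there is an $r$-core $(D,S)$ with $S\subseteq W$.}
For $r=1$, let $S\subseteq W$ be connected with $\chi(S)=\chi(W)$. If $X$ is a proper subset of $S$ with $\chi(X)>s$, then $X$ is not $1$-closed
in $S$, by \ref{rooted} with $A=S\setminus X$ and $Z=X$. So $(S,S)$ is a $1$-core.

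Now assume (1) for $r$, let $\chi(W)\ge\sigma_{r+2}$, and suppose that there is no $(r+1)$-core within $W$. We will check that $G[W]$ satisfies
the hypothesis of \ref{bags} with $\sigma=\sigma_r$ and $\mu=\Lambda\sigma_{r+1}$. Since $\Lambda\mu=\sigma_{r+2}$, that will be a contradiction.

Let $Y\subseteq W$ with $\chi(Y)\ge\mu$. Choose $X$ minimal such that $X$ is $(r+1)$-closed in $W$ and $\chi(X\cap Y)\ge\sigma_{r+1}$. Then
$\chi(X\cap Y)<\mu$, for otherwise $(X\cap Y,X)$ would be an $(r+1)$-core, by minimality and the third bullet. By the inductive hypothesis there
is an $r$-core $(D,S)$ with $S\subseteq X\cap Y$. Choose $C$ minimal such that $S\subseteq C\subseteq X$ and $C$ is $(r+1)$-closed in $W$. Then
$\chi(C\cap Y)\le\mu$, and $C$ is connected since $S$ is.

Let $u\in W$ attach to $C$. Then $C\setminus N(u)$ is $r$-closed in $C$, because a broom showing otherwise has its root in $N(u)$, and adding
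$u$ as a new root would show that $C$ is not $(r+1)$-closed in $W$. This has two consequences. First, $C\setminus N(u)$ is $(r+1)$-closed in $W$,
so by the minimality of $C$ it does not include $S$. Second, $S\setminus N(u)$ is $r$-closed in $S$. Since $(D,S)$ is an $r$-core, it follows that
$\chi(D\setminus N(u))\le\sigma_r$. Thus $(D,C)$ is a $\sigma_r$-bag of $G[W]$, as required. This proves (1).

\bigskip
Since $\chi(G)\ge\sigma_t$, there is a $(t-1)$-core $(D,S)$. For each $u\in D$, the set $S\setminus(N(u)\cup\{u\})$ is $(t-1)$-closed in $S$,
because $G$ contains no $(t,p)$-broom. As $u$ has no neighbour in this set and $\sigma_{t-1}\ge1$, it follows that $u$ is $\sigma_{t-1}$-dense to
$D$. This contradicts \ref{dense} with $D_1=\cdots=D_{k+1}=D$, and so proves \ref{mosaic}.~\bbox

\section{Finding a test vertex}

For the rest of the paper, $t$ and $n$ satisfy the hypotheses of \ref{descent}. Choose an integer $c_0\ge1$ such that
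$\chi(R)\le\omega(R)^{c_0}$ whenever $R$ is $P_{t-1}$-free or belongs to $\mathcal C_{n+1}$. A $P_t$-free graph contains no $(t,1)$-broom, so
\ref{mosaic} applies to it with $p=1$.

Let $Q_1$ be the one-vertex graph. For $r\ge1$, form $Q_{r+1}$ from $t-1$ disjoint copies of $Q_r$ (its {\em fibres}), taken in order, by making
consecutive fibres complete. Let $m=|V(Q_t)|=(t-1)^{t-1}$. In a model $(A_x:x\in V(Q))$, a vertex of $A_x$ is {\em full} if it has a neighbour in
$A_y$ for every $y$ adjacent to $x$.

\begin{thm}\label{model}
There is an integer $c_1\ge1$ with the following property. If $G$ is $P_t$-free and $(k,s)$-shallow, with $k\ge2$ and $\chi(G)\ge k^{c_1}s$, then
$G$ has a model $(A_x)$ of $Q_t$ in which, for each $x$, the set of full vertices of $A_x$ has chromatic number at least $s$.
\end{thm}
\Proof
We first show:
\step{1}{For each $r\ge1$ there is an integer $e_r\ge0$ such that if $G$ is $P_t$-free and $(k,s)$-shallow, and $\lambda\ge k\ge2$, and
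$\chi(G)\ge\lambda^{e_r}s$, then $G$ has a model $(A_x)$ of $Q_r$ with $\chi(A_x)\ge s$ for all $x$, such that $A_x,A_y$ are $\lambda$-linked
for all adjacent $x,y$.}
We may take $e_1=0$. Given $e_r$, let $e=\max(e_r,c_0)+1$ and $e_{r+1}=6t^2e$. If $\chi(G)\ge\lambda^{e_{r+1}}s$, then by \ref{mosaic} there is a
$(k,\lambda^e,s)$-mosaic whose pattern $R$ satisfies $\chi(R)\ge\lambda^e>\omega(R)^{c_0}$. So $R$ has an induced path with $t-1$ vertices, say
$1\LL t-1$ in order. For each $i$, apply the inductive hypothesis to $G[B_i]$, with $s$ replaced by $\chi(B_i)/\lambda^{e_r}\ge s$. Since
$B_i,B_{i+1}$ are $\lambda^e$-linked and $e\ge e_r+1$, each set of the model in $B_i$ is $\lambda$-linked to each set of the model in $B_{i+1}$.
Together the $t-1$ models form the required model of $Q_{r+1}$. This proves (1).

\bigskip
Let $c_1=me_t+1$, and apply (1) with $r=t$, with $\lambda=k^m\ge2m$, and with $2s$ in place of $s$. For adjacent $x,y$, the vertices of $A_x$ with
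no neighbour in $A_y$ have chromatic number less than $\chi(A_x)/(2m)$. So the full vertices of $A_x$ have chromatic number at least
$\chi(A_x)/2\ge s$. This proves \ref{model}.~\bbox

The next result, and the idea of its proof, are adapted from the lemma on ``two-labeled lifts'' of Huang, Zhou and Zhou~\cite{HZZEH}. In its
statement, $b_x$ may or may not belong to $A_x$.

\begin{thm}\label{lift}
Let $(A_x)$ be a model of $Q_{t-1}$ in a $P_t$-free graph $F$, and for each $x$ let $b_x\in V(F)$, with the sets $A_x\cup\{b_x\}$ pairwise
disjoint. Suppose that for all distinct $x,y$:
\begin{itemize}
\item if $x,y$ are adjacent, then $b_x$ has a neighbour in $A_y$; and
\item if $x,y$ are nonadjacent, then $A_x\cup\{b_x\}$ and $A_y\cup\{b_y\}$ are anticomplete.
\end{itemize}
Let $w$ be a vertex in none of these sets, nonadjacent to every $b_x$. Then for some $x$, $w$ has no neighbour in $A_x$.
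\end{thm}
\Proof
Let $Q$ be an induced subgraph of $Q_{t-1}$. Say a vertex $u$ {\em fits} $Q$ if for every $x\in V(Q)$, it is not in $A_x\cup\{b_x\}$, has a
neighbour in $A_x$, and is nonadjacent to $b_x$.

\step{1}{Let $1\le r\le t-1$, and let $u$ fit an induced copy $Q$ of $Q_r$. Then there is an induced path $y_1\hbox{-}\cdots\hbox{-}y_r$ of $Q$
such that $\{u\},A_{y_1},\{b_{y_2}\}\LL\{b_{y_r}\}$, in this order, form a model of $P_{r+1}$.}
This is clear for $r=1$. Assume it for some $r\le t-2$, and let $u$ fit a copy of $Q_{r+1}$, with fibres $Q^1\LL Q^{t-1}$.

Let $t-r\le i\le t-2$ and $x\in V(Q^i)$. We claim that $b_x$ is adjacent to $b_y$ for some $y\in V(Q^{i+1})$. If not, then $b_x$ fits $Q^{i+1}$,
and the inductive hypothesis gives a path $y_1\hbox{-}\cdots\hbox{-}y_r$ of $Q^{i+1}$. Choose any $x_h\in V(Q^h)$ for $1\le h<i$. Then
$$A_{x_1}\LL A_{x_{i-1}},\{b_x\},A_{y_1},\{b_{y_2}\}\LL\{b_{y_r}\}$$
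is a model of $P_{i+r}$, which is impossible since $i+r\ge t$. This proves the claim.

Hence we can choose $x_i\in V(Q^i)$ for $i=t-r\LL t-1$ in turn so that $b_{x_{t-r}}\hbox{-}\cdots\hbox{-}b_{x_{t-1}}$ is a path. For any
$x_{t-r-1}\in V(Q^{t-r-1})$, the path $x_{t-r-1}\hbox{-}\cdots\hbox{-}x_{t-1}$ satisfies (1) for $r+1$. This proves (1).

\bigskip
If $w$ had a neighbour in every $A_x$, it would fit $Q_{t-1}$, and (1) would give a model of $P_t$. This proves \ref{lift}.~\bbox

We deduce that there is a vertex $v$ such that adjacency to $v$ forces completeness to one of a few large sets:

\begin{thm}\label{test}
Let $G$ be $P_t$-free and $(k,s)$-shallow, with $k\ge2$, and let $N\subseteq V(G)$ with $\chi(N)\ge k^{c_1}s$. Then there exist $v\in N$ and
$E_1\LL E_m\subseteq N$, each with chromatic number at least $s$, such that every neighbour of $v$ in $V(G)\setminus N$ is complete to one of
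$E_1\LL E_m$.
\end{thm}
\Proof
Let $(A_x)$ be a model of $Q_t$ in $G[N]$ as in \ref{model}, and let $Q^1\LL Q^{t-1}$ be the fibres of $Q_t$. Let $E_1\LL E_m$ be the sets of full
vertices of the $m$ sets $A_x$. Choose $x_1\in V(Q^1)$ and $v\in A_{x_1}$. Suppose that $w\notin N$ is adjacent to $v$, and that for each $x$ some
full vertex $b_x\in A_x$ is nonadjacent to $w$. For $2\le i\le t-1$, by \ref{lift} there exists $x_i\in V(Q^i)$ such that $w$ has no neighbour in
$A_{x_i}$. But then $\{w\},A_{x_1}\LL A_{x_{t-1}}$ is a model of $P_t$, a contradiction. This proves \ref{test}.~\bbox

\section{Making longer tails}

Let $G$ have an $n$-frame, and let $B\subseteq V(G)$. A vertex $v\in B$ is {\em $\sigma$-exposed in $B$} if there is a connected set
$Z\subseteq B\setminus\{v\}$ with $\chi(Z)\ge\sigma$, such that $v$ has a neighbour in $Z$ and no other vertex of $T_v$ does. Contracting $Z$ then
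lengthens the path on $T_v$ by one vertex. We first show that most vertices are exposed.

\begin{thm}\label{exposed}
Let $G$ be $(k,\sigma)$-shallow, with $k\ge2$; let $F$ be an $n$-frame for $G$; and let $B\subseteq V(G)$. Then the set of vertices of $B$ that are
not $\sigma$-exposed in $B$ has chromatic number less than $k^{c_1}\sigma$.
\end{thm}
\Proof
Suppose not. Apply \ref{model} to this set, and keep one fibre. We obtain a model $(A_x)$ of $Q_{t-1}$, with $\chi(A_x)\ge\sigma$ for all $x$, and
full vertices $v_x\in A_x$ that are not $\sigma$-exposed in $B$. If $x,y$ are adjacent, then $v_x$ has a neighbour in $A_y$, and hence so does some
other vertex of $T_{v_x}$. Thus $n\ge1$, and by the third property of frames, $b_x=v_x^1$ has a neighbour in $A_y$. If $x,y$ are distinct and
nonadjacent, then $A_x\cup\{b_x\}$ and $A_y\cup\{b_y\}$ are anticomplete, by the second property. But the apex is complete to every $A_x$ and
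nonadjacent to every $b_x$, contrary to \ref{lift}. This proves \ref{exposed}.~\bbox

The next result is the only place where we use the hypothesis about $\mathcal C_{n+1}$.

\begin{thm}\label{pure}
There is an integer $c_2\ge1$ with the following property. Let $G\in\mathcal C_n$ be $(k,s)$-shallow, with $k\ge2$, and let $U,W\subseteq V(G)$ be
disjoint, with $|U|\le s$ and $\chi(W)\ge k^{c_2}s$. Then there exists $N\subseteq W$ with $\chi(N)\ge s$ such that at most $|U|/k$ vertices of $U$
are mixed on $N$.
\end{thm}
\Proof
Let $e=\max(c_1+1,c_0+4)$ and $c_2=6t^2e$, and put $\lambda=k^e$. Let $F$ be an $n$-frame for $G$, and suppose that there is no such $N$; in
particular $U\ne\emptyset$. By \ref{mosaic}, $G[W]$ has a $(k,\lambda,s)$-mosaic with ratio at least $\lambda$, with pattern $R$ and sets
$M_i,B_i$ say.

For each $i$ let $\sigma_i=\chi(B_i)/\lambda\ge s$. By \ref{exposed}, there is a connected set $N_i$ of vertices that are $\sigma_i$-exposed in $B_i$,
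with $\chi(N_i)\ge\chi(B_i)/2\ge s$. Let $L_i$ be the set of vertices of $U$ that are mixed on $N_i$; thus $|L_i|>|U|/k$. For $u\in U$, let
$I_u=\{i\in V(R):u\in L_i\}$.

\step{1}{$\chi(R[I_u])\le2k^{c_0}$ for each $u\in U$.}
For each $i\in I_u$, choose $b_i\in N_i$ nonadjacent to $u$, and choose $Z_i\subseteq B_i\setminus\{b_i\}$ showing that $b_i$ is $\sigma_i$-exposed
in $B_i$. From the definition of a mosaic, $(Z_i:i\in I_u)$ is a model of $R[I_u]$. Let $I$ be the set of $i\in I_u$ such that $u$ has a neighbour
in $Z_i$, and let $J=I_u\setminus I$.

If $i_1\hbox{-}\cdots\hbox{-}i_{t-1}$ were an induced path of $R[J]$, then $\{u\},N_{i_1}\cup Z_{i_1},Z_{i_2}\LL Z_{i_{t-1}}$ would be a model of
$P_t$ in $G$. So $R[J]$ is $P_{t-1}$-free, and $\chi(R[J])\le k^{c_0}$.

Take the subgraph of $F$ induced on the union of $\{u\}$ and the sets $Z_i$ and $T_{b_i}$ for $i\in I$, which are pairwise disjoint. Contract each
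$Z_i$ to a single vertex $z_i$, and call the result $F'$. It has a model in $F$ and so is $P_t$-free, and the vertices $z_i$ induce a copy of
$R[I]$. We claim that $F'$ is an $(n+1)$-frame for this copy, with tails $\{z_i\}\cup T_{b_i}$ and with $z_i^1=b_i$. We check the four properties:
\begin{itemize}
\item The path $z_i\hbox{-}b_i\hbox{-}b_i^1\hbox{-}\cdots\hbox{-}b_i^n$ is induced, from the choice of $Z_i$.
\item If $i,j\in I$ are distinct and nonadjacent, then $M_i,M_j$ are anticomplete. So $T_v,T_w$ are anticomplete for all $v\in M_i$ and $w\in M_j$,
and hence so are the tails of $z_i,z_j$.
\item If $i\ne j$ and $z_j$ has a neighbour in $T_{b_i}$, then so does some $z\in Z_j$. By the second property of $F$, $z$ is adjacent to $b_i$,
and so $z_j$ is adjacent to $b_i$.
\item The vertex $u$ is adjacent to every $z_i$ and to no $b_i$, and serves as the apex.
\end{itemize}
Thus $R[I]\in\mathcal C_{n+1}$, and $\chi(R[I])\le k^{c_0}$. This proves (1).

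\bigskip
Let $\mu=\max_i\chi(M_i)$; then $\mu\ge s\ge|U|$. Sharing out the colour classes of an optimal colouring, we can partition each $M_i$ into (possibly
empty) sets $M_{i,u}\;(u\in L_i)$ with
$$\chi(M_{i,u})\le\lceil\mu/|L_i|\rceil\le k\mu/|U|+1\le2k\mu/|U|.$$
By (1), for each $u\in U$ the union of the sets $M_{i,u}\;(i\in I_u)$ has chromatic number at most $4k^{c_0+1}\mu/|U|$. Summing over $u$, we find
that the mosaic has ratio at most $4k^{c_0+1}<\lambda$, a contradiction. This proves \ref{pure}.~\bbox

\section{Making the graph shallower}

We need one more lemma, to use when $k$ has become bounded. The path argument of Gy\'arf\'as~\cite{gyarfasworld} (a proof is also given
in~\cite{poly6}) shows that if $G$ is $P_t$-free and $\chi(N(v))\le x$ for every vertex $v$, then $\chi(G)\le(t-2)x+1$. This implies:

\begin{thm}\label{bounded}
If $G$ is $P_t$-free and $(k,s)$-shallow, then $\chi(G)\le t^ks$.
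\end{thm}
\Proof
Let $\mathcal S$ show that $G$ is $(k,s)$-shallow, and let $Z$ be the forbidden set of the empty sequence. If $k=0$ then $Z=V(G)$ and the claim holds.
Otherwise, for each $v\notin Z$, the members of $\mathcal S$ that begin with $v$ show that $G[N(v)]$ is $(k-1,s)$-shallow. By induction on $k$, and
Gy\'arf\'as' result applied to $G\setminus Z$, we have $\chi(G)\le s+(t-2)t^{k-1}s+1\le t^ks$. This proves \ref{bounded}.~\bbox

Repeated use of \ref{test} and \ref{pure} does not directly produce a large clique. It produces a large set with small stability number, and
\ref{EH} tells us that this is enough. We can now prove \ref{descent}, in the following form:

\begin{thm}\label{descent2}
The class $\mathcal C_n$ is polynomially $\chi$-bounded.
\end{thm}
\Proof
Let $\beta$ be as in \ref{EH}. A {\em witness} in a graph $G$ is a set $S\subseteq V(G)$ with $\alpha(S)^{\beta+1}\le|S|$. Let $\theta(G)$ be the
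maximum cardinality of a witness. Every clique is a witness, and a witness that is not a clique satisfies $\alpha(S)^\beta<|S|$. So by \ref{EH},
$$\omega(G)\le\theta(G)\le\omega(G)^\beta$$
for every $P_t$-free graph $G$. Define
$$e=2(\beta+1),\qquad k_0=4^{e^m},\qquad c=2c_1+4c_2+k_0,\qquad d=4ce^m.$$
Note that $t\le m\le e^m\le k_0<c$. It suffices to show that $\chi(G)\le\theta(G)^d$ for all $G\in\mathcal C_n$.

Let $G$ be a counterexample with as few vertices as possible, and write $\chi,\omega,\theta$ for $\chi(G),\omega(G),\theta(G)$. Then
$\theta\ge\omega\ge2$. Moreover $\omega>k_0$, since otherwise \ref{bounded} gives $\chi\le t^{k_0}\le2^d\le\theta^d$. We will prove the following.

\step{$*$}{Let $k$ be an integer with $k_0\le k<\omega$. If $G$ is $(k^2,\chi/k^{2c})$-shallow, then $G$ is $(k,\chi/k^c)$-shallow.}
Let $s=\chi/k^{2c}$ and $s'=k^{2c_1}s$. Since $k\le\theta$, we have $s\ge\theta^{d-2c}\ge\theta^3$. For $0\le a\le m$ let $\ell_a=k^{1/e^a}$; so
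$\ell_0=k$ and $\ell_m\ge4$. Call a witness {\em big} if it has cardinality at least $2\theta/\ell_m$. Since
$$s^{1/d}\ge\theta k^{-2c/d}=\theta\ell_m^{-1/2}\ge2\theta/\ell_m,$$
the minimality of $G$ implies that every set with chromatic number at least $s$ includes a big witness.

Say a sequence $(v_1\LL v_j)$ of pairwise adjacent vertices is {\em supported} if there are pairwise disjoint sets $N_1\LL N_j\subseteq V(G)$, and
big witnesses $W_{i,1}\LL W_{i,m}\subseteq N_i$ for $1\le i\le j$, such that for each $i$:
\begin{itemize}
\item $v_i\in N_i$, and $\chi(N_i)\le2s'$;
\item every neighbour of $v_i$ in $V(G)\setminus N_i$ is complete to one of $W_{i,1}\LL W_{i,m}$; and
\item at most $\theta/k^2$ vertices of $\bigcup_{h<i}\bigcup_aW_{h,a}$ are mixed on $N_i$.
\end{itemize}
The empty sequence is supported, and so is every initial segment of a supported sequence.

\step{1}{No supported sequence has length $k$.}
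Suppose that $(v_1\LL v_k)$ is supported, with notation as above. Let $W'_{h,a}$ be the set of vertices in $W_{h,a}$ that are not mixed on $N_i$ for
any $i>h$. Then $|W'_{h,a}|\ge2\theta/\ell_m-\theta/k\ge\theta/\ell_m$.

Let $h<i$. For some $a$, the vertex $v_i$ is complete to $W_{h,a}$. Each vertex of $W'_{h,a}$ then attaches to $N_i$ and is not mixed on it. So for
all $h<i$ there exists $a$ such that $W'_{h,a}$ is complete to $N_i$, and in particular to $W'_{i,a}$.

We define $J_0\supseteq J_1\supseteq\cdots\supseteq J_m$ with $|J_a|\ge\ell_a$, starting from $J_0=\{1\LL k\}$. Given $J_{a-1}$, let $S$ be the union of
the disjoint sets $W'_{i,a}\;(i\in J_{a-1})$. Then
$$|S|\ge\ell_{a-1}\theta/\ell_m\ge\ell_{a-1}^{1/2}\theta=\ell_a^{\beta+1}\theta>\theta.$$
So $S$ is not a witness, and hence it includes a stable set of cardinality more than $\ell_a\theta^{1/(\beta+1)}$. This stable set has at most
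$\theta^{1/(\beta+1)}$ vertices in each $W'_{i,a}$, because $W_{i,a}$ is a witness. Let $J_a$ be the set of $i\in J_{a-1}$ such that the stable set
meets $W'_{i,a}$; then $|J_a|\ge\ell_a$.

Since $\ell_m\ge4$, there exist $h<i$ in $J_m$. But then for every $a$, the sets $W'_{h,a},W'_{i,a}$ are not complete, a contradiction. This
proves (1).

\step{2}{Let $(v_1\LL v_j)$ be supported, and let $Z$ be the set of vertices $v$ adjacent to all of $v_1\LL v_j$ such that $(v_1\LL v_j,v)$ is not
supported. Then $\chi(Z)\le\chi/k^c$.}
Let $N_i$ and $W_{i,a}$ be as above; by (1), $j<k$. Suppose that $\chi(Z)>\chi/k^c=k^{4c_2+k_0}s'$. Let $W=Z\setminus(N_1\cup\cdots\cup N_j)$, and let
$U$ be the union of all the sets $W_{i,a}$. Then $U,W$ are disjoint, and
$$\chi(W)\ge k^{4c_2+k_0}s'-2ks'\ge k^{4c_2}s',\qquad|U|\le km\theta\le k^2\theta\le\theta^3\le s'.$$
Since $G$ is $(k^4,s')$-shallow, \ref{pure} gives $N_{j+1}\subseteq W$ with $\chi(N_{j+1})\ge s'$, on which at most $|U|/k^4\le\theta/k^2$ vertices of
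$U$ are mixed. By deleting vertices from $N_{j+1}$, we may assume that $s'\le\chi(N_{j+1})\le2s'$.

Since $G$ is $(k^2,s)$-shallow and $s'=(k^2)^{c_1}s$, we can apply \ref{test} to $N_{j+1}$, obtaining $v$ and $E_1\LL E_m$. Each $E_a$ includes a big
witness $W_{j+1,a}$. Then $(v_1\LL v_j,v)$ is supported, contradicting that $v\in Z$. This proves (2).

\bigskip
By (1) and (2), the set of supported sequences shows that $G$ is $(k,\chi/k^c)$-shallow. This proves ($*$).

Now let $k$ be the largest number of the form $k_0^{2^i}$, with $i\ge0$ an integer, that is less than $\omega$. Then $k^2\ge\omega$ and
$\chi/k^{2c}\ge1$, so $G$ is $(k^2,\chi/k^{2c})$-shallow. Applying ($*$) to $k,k^{1/2},k^{1/4}\LL k_0$ in turn, we deduce that $G$ is
$(k_0,\chi/k_0^c)$-shallow. But then \ref{bounded} gives $\chi\le t^{k_0}\chi/k_0^c<\chi$, a contradiction. This proves \ref{descent2}, and completes
the proofs of \ref{paths}, \ref{brooms} and \ref{union}.~\bbox

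\end{document}
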